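\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,float}
\usepackage[margin=1in]{geometry}
\floatstyle{ruled}
\newfloat{algorithm}{tbp}{loa}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newcommand{\bd}{\mathbf d}
\newcommand{\bb}{\mathbf b}
\newcommand{\cP}{\mathcal P}
\newcommand{\cH}{\mathcal H}
\newcommand{\E}{\mathbb E}
\newcommand{\sm}{\setminus}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\WBCut}{\textsf{\textup{WeightedBalCutPrune}}}
\newcommand{\Route}{\texttt{\textup{Route}}}

\title{Deterministic Weighted Expander Decomposition\\with Almost Optimal Overhead in Almost-linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a deterministic algorithm that, for any fixed $\delta>0$, computes an $(\epsilon,\Omega(\epsilon/(\log n\log\log n)))$-expander decomposition of a graph with edge weights and vertex demands at most $U$, in time $m^{1+\delta}\log^{O(1)}(mU)$. This is within a factor $O(\log\log n)$ of optimal, a guarantee previously known only in polynomial time. We then study the remaining factor. We remove it, in randomized polynomial time, when clusters may route their flow through the whole graph, and we disprove a conjecture of Anand that would have removed it in general.
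\end{abstract}

\section{Introduction}

An \emph{$(\epsilon,\phi)$-expander decomposition} splits a graph into induced subgraphs of conductance at least $\phi$ by deleting an $O(\epsilon)$ fraction of its edges \cite{KVV04}. The ratio $\epsilon/\phi$ is called the \emph{overhead}. Decompositions with overhead $O(\log n)$ always exist, and the hypercube shows that this is best possible \cite{AALG18}.

Following Spielman and Teng \cite{ST04}, randomized near-linear time algorithms reached overhead $O(\log^3n)$ \cite{SW19} and then $O(\log^2n)$ \cite{ADK23}, also for vertex demands \cite{ADK25,Vau26}. In polynomial time, recursive use of \cite{ARV09} gives $O(\log^{3/2}n)$. This was recently lowered to $\log^{1+o(1)}n$ by Bansal, Jambulapati and Saranurak \cite{BJS26}, and to $O(\log n\log\log n)$ by Anand \cite{Ana26}. Both algorithms round a linear program, and both produce \emph{flow} expanders, which is a stronger guarantee.

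Fast deterministic algorithms have lagged behind. The first is due to Chuzhoy et al.\ \cite{CGL20}. Li and Saranurak \cite{LS21} extended it to edge weights and vertex demands bounded by $U$, with overhead $\log^{O(r^4)}m\log U$ in time $m\cdot(mU)^{O(1/r)}\log(mU)$. For unweighted graphs and $\phi\ge m^{-o(1)}$, Chuzhoy \cite{Chu23} obtained overhead $\log^{9+o(1)}n$ in time $m^{1+o(1)}$.

In this note, we obtain overhead $r^{O(r)}\log n\log\log n$ deterministically, in the full setting of \cite{LS21} (Theorem~\ref{thm:decomp}). For constant $r$ this matches Anand's bound, flow expansion included, in time $m^{1+O(1/r)}\log^{O(1)}(mU)$. Letting $r$ grow slowly gives overhead $\log n\,(\log\log n)^{1+o(1)}$ in almost-linear time. To our knowledge, no such algorithm, even a randomized one, had overhead below $\log^{3/2}n$.

We do not reach overhead $O(\log n)$ for induced expanders. Section~\ref{sec:loglog} gives two results on that question. First, $O(\log n)$ is achievable, and tight, if the clusters route their demands simultaneously in the whole graph. Second, the ``fine-grained flow-cut gap'', which Anand conjectured to be constant, is $\Omega(\sqrt{\log\log n})$.

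\subsection{Preliminaries}

Graphs are undirected, with $n$ vertices and $m$ edges, and the input has no isolated vertices. Edge weights $w(e)$ are integers in $[1,U]$, and demands $\bd(v)$ are integers in $[0,U]$, not all zero. (The real values allowed in \cite{LS21} can be rounded up at the cost of constant factors.) We write $w(A,B)$ for the weight of the edges between $A$ and $B$, and $w(\cP)$ for the weight of the edges joining different parts of a partition $\cP$. The \emph{entropy} of a partition of a set $Y$ is
\[ \cH(\cP)=\sum_{P\in\cP}\frac{\bd(P)}{\bd(Y)}\log_2\frac{\bd(Y)}{\bd(P)}\le\log_2n. \]
For edge lengths $\ell\ge0$, let $\dist_\ell$ be the shortest-path distance and $w(\ell)=\sum_ew(e)\ell(e)$. A pseudometric $D$ on $V$ gives each edge $uv$ the length $D(u,v)$, which defines $w(D)$. Logarithms and exponentials are needed only up to constant factors in Section~\ref{sec:main}, and to polynomially many bits in Section~\ref{sec:loglog}.

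\begin{theorem}[\cite{BCK23}]\label{thm:mcf}
In a directed graph with $m$ arcs and integer capacities and costs of absolute value at most $W$, an integral minimum-cost flow, and hence a minimum $s$--$t$ cut, can be computed deterministically in time $m^{1+o(1)}\log^{O(1)}(mW)$.
\end{theorem}

With dynamic trees \cite{ST83}, an integral flow of value $F$ can be made acyclic and split into $F$ unit paths, reporting their endpoints, in time $\tilde O(m+F)$. If the paths are later given multiplicities, repeating the decomposition with a second counter on each edge gives the resulting edge loads in the same time.

\section{Weighted \textsf{BalCutPrune} and Expander Decomposition}\label{sec:main}

We begin with the notions of \cite{LS21} and the stronger form of expansion that our algorithm certifies.

\begin{defn}[Sparsity and linkedness]
The \emph{$\bd$-sparsity} of $G$ is the minimum of the ratio $w(S,V\sm S)/\min\{\bd(S),\bd(V\sm S)\}$ over $0<\bd(S)<\bd(V)$. We call $\bd$ \emph{$\psi$-linked} in $G$ if every pseudometric $D$ on $V$ satisfies
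\[ \psi\cdot\min_{o\in V}\sum_{v}\bd(v)D(v,o)\le w(D). \]
\end{defn}

Cut metrics show that linkedness implies $\bd$-sparsity at least $\psi$. By linear programming duality, it also implies flow expansion: the \emph{product demand}, which sends $\bd(u)\bd(v)/\bd(V)$ between each pair $\{u,v\}$, can be routed with congestion $1/\psi$. A connected graph is always $(1/\bd(V))$-linked, so we assume $\psi\ge1/\bd(V)$, and we round $\psi$ to a power of two.

\begin{defn}[Weighted expander decomposition]
A partition $\cP$ of $V$ is an \emph{$(\epsilon,\psi)$-expander decomposition} if $2w(\cP)\le\epsilon\,\bd(V)$ and each $G[P]$, $P\in\cP$, has $\bd|_P$-sparsity at least $\psi$.
\end{defn}

\begin{defn}[\WBCut]
Given $G$, $\bd$ and $0<\psi\le1$, an $\alpha$-approximate solution is a partition $(A,B)$ of $V$ with $w(A,B)\le\alpha\psi\min\{\bd(A),\bd(B)\}$ such that either
\begin{enumerate}
\item \textbf{(Cut)} both sides have demand at least $\bd(V)/3$; or
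\item \textbf{(Prune)} $\bd(A)\ge\bd(V)/2$ and $G[A]$ has $\bd|_A$-sparsity at least $\psi$.
\end{enumerate}
\end{defn}

Fix an integer $r\ge2$, and let $T_r$ stand for a time bound of the form
\[ T_r=m^{1+O(1/r)+o(1)}\,(r\log m)^{O(r)}\,\log^{O(1)}(mU). \]
The middle factor is $m^{O(1/r)}$ when $r\le\sqrt{\log m/\log\log m}$. Our main results are the following.

\begin{theorem}\label{thm:wbcut}
There is a deterministic algorithm that solves $(r^{O(r)}\log n)$-approximate \WBCut\ in time $T_r$.
\end{theorem}

\begin{theorem}\label{thm:decomp}
There is a deterministic algorithm that, given $\epsilon\in(0,1]$, computes in time $T_r$ an $(\epsilon,\psi)$-expander decomposition with
\[ \psi=\frac{\epsilon}{r^{O(r)}\log n\log\log n}. \]
Moreover, $\bd|_P$ is $\psi$-linked in $G[P]$ for every part $P$.
\end{theorem}

The factor in Theorem~\ref{thm:wbcut} was $\log^{O(r^4)}m$ in \cite{LS21}, and $\log^{8+o(1)}n$ for unweighted graphs in \cite{Chu23}. (With randomization, balanced cuts can be approximated within $O(\sqrt{r\log n})$ \cite{She09}.) Deriving Theorem~\ref{thm:decomp} from Theorem~\ref{thm:wbcut} would cost another logarithm, so we prove both from common subroutines.

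\subsection{Routing Prescribed Pairs}

Each level of the $j$-tree recursion in \cite{LS21} loses a polylogarithmic factor. We use a recursion that loses only $\mathrm{poly}(r)$ per level in the \emph{length} of paths. It loses much more in congestion, but multiplicative weights will turn that loss into running time. This strategy, and the idea of adding matchings between distant sets, come from Chuzhoy's distanced matching game \cite{Chu23}; see also \cite{HHG22}. Constant-factor approximations for multicommodity flow are known \cite{HHL24,HLS24}. We give a direct construction because we need a deterministic one that handles weights and returns a dual solution.

It helps to forget the graph at first. Let $Q$ be a set of $N$ disjoint pairs $(s_q,t_q)$ of terminals. The algorithm may \emph{request} a subset $P\subseteq Q$. A \emph{host} answers with an arbitrary matching, possibly empty, between the sources and the sinks of $P$. Its edges are called \emph{links}. A pair of $P$ is \emph{missed} if both of its terminals are left unmatched. Set
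\[ k=r^2,\qquad h=20k^2,\qquad \tau=\lceil(2N)^{1/k}\rceil,\qquad K=\lceil N^{1/r}\rceil, \]
\[ R=81k\tau^2\lceil1+\log_2N\rceil,\qquad \eta=32hR\tau. \]

\begin{algorithm}[H]
$\Route(Q,j)$, where $|Q|\le K^j$:
\begin{enumerate}
\item If $j=0$, request the single pair. It is either missed or routed by a link. Return.
\item Split $Q$ into at most $K$ groups of size at most $K^{j-1}$. For each group $P$, run \emph{phases} until $P$ is empty. A phase sets $p=|P|$, lets $H$ be the empty graph on the terminals of $P$, and repeats the following \emph{round} while $|P|>p/2$.
\begin{enumerate}
\item Run $\Route(P,j-1)$ and act as its host. Answer each request by greedily matching sources to sinks along paths of at most $h$ edges in $H$, until no such path remains. Delete an edge of $H$ once it has been used by $\eta$ paths. Remove the routed pairs from $P$; their walks expand into walks over the links of $H$.
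\item If still $|P|>p/2$, apply Lemma~\ref{lem:separate} to get $P'\subseteq P$, and request $P'$. Add the returned links to $H$, and remove the missed pairs from $P$.
\end{enumerate}
\end{enumerate}
\end{algorithm}

\begin{lem}\label{lem:route}
Let $L=h^r=r^{O(r)}$. There is an integer $\Gamma=N^{O(1/r)}(r\log N)^{O(r)}$ such that, against any host, $\Route(Q,r)$ makes at most $\Gamma$ requests and takes $O(N\Gamma)$ time. Each pair is either missed in some request or routed on a walk of at most $L$ links. The walks use each link at most $\Gamma$ times in total.
\end{lem}

The analysis needs two facts. The first is proved by ball carving, as for neighborhood covers \cite{ABCP98}.

\begin{lem}\label{lem:separate}
Let $H$ be a simple graph on at most $2N$ vertices, and let $P$ be a set of disjoint pairs, each at distance more than $h$. In time $O(\tau^2(|V(H)|+|E(H)|))$ we can find $P'\subseteq P$ with $|P'|\ge|P|/(4\tau)$ and $\dist_H(s_q,t_{q'})>2k$ for all $q,q'\in P'$.
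\end{lem}

\begin{proof}
Let the \emph{size} of a vertex set be the sum of $1+\deg_H(v)$ over it, so the total size is at most $\tau^{2k}$. Initially all sources are \emph{live}. While a live source $x$ exists, let $B_i$ be the ball of radius $4ki$ around $x$ in the remaining graph. Take the least $i\ge0$ for which $B_{i+1}$ has at most $\tau$ times as many live sources as $B_i$, and at most $\tau^2$ times its size. Each condition fails at most $k$ times, so $i\le2k$. \emph{Select} the live sources in $B_i$, kill all sources in $B_{i+1}$, and remove the ball of radius $4ki+2k$ as a \emph{piece}. The search time is charged to the size of $B_i$.

Live sources stay at $H$-distance more than $2k$ from all removed vertices. Indeed, by induction a path of at most $2k$ edges from a live source lies in the remaining graph, and if it meets the new piece then that source is killed. For the same reason, the $2k$-neighborhood in $H$ of a selected source lies inside its piece.

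At least $|P|/\tau$ sources are selected. Pieces have diameter at most $16k^2+4k\le h$, so no selected source shares a piece with its own sink. Color each piece red with probability $1/2$, and let $P'$ consist of the selected pairs whose source is in a red piece and whose sink is not. Each selected pair qualifies with probability at least $1/4$, and conditional expectations derandomize this in linear time.
\end{proof}

The second fact is a known bound on parallel greedy graphs \cite{BHHT25}, whose short proof we include.

\begin{lem}\label{lem:girth}
Suppose a graph on $\nu$ vertices is a union of matchings $M_1,M_2,\dots$, and the ends of each edge of $M_i$ are at distance more than $2k$ in $\bigcup_{i'<i}M_{i'}$. Then it has at most $k\nu^{1+1/k}$ edges.
\end{lem}

\begin{proof}
Call a walk \emph{increasing} if it has $k$ edges and their indices strictly increase. Suppose two such walks have the same start and the same end. After their common final segment is removed, their last edges are distinct and share a vertex, so one of them has a larger index than every other remaining edge. Those other edges join its ends by a walk of length less than $2k$, a contradiction. So there are at most $\nu^2$ increasing walks.

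Every subgraph with at least $k\nu/2$ edges contains an increasing walk: put a walker on each vertex, swap walkers across the edges in order, and note that the average walker takes at least $k$ steps. Hence a subgraph with $e$ edges contains at least $e-k\nu/2$ increasing walks. If $|E|>k\nu$, keep each edge with probability $\theta=k\nu/|E|$. Taking expectations gives $\theta^k\nu^2\ge k\nu/2\ge\nu$, which is the claimed bound.
\end{proof}

\begin{proof}[Proof (Lemma~\ref{lem:route})]
We show by induction on $j$ that each group takes at most $R$ rounds. A call on $Q$ then makes at most $KR$ requests, of total size at most $R|Q|$.

Consider a phase. A pair that survives step (a) was missed by a maximal answer, so its terminals are at distance more than $h$ in the current $H$. Thus Lemma~\ref{lem:separate} applies and $|P'|\ge p/(8\tau)$. New links join vertices at distance more than $2k$, so Lemma~\ref{lem:girth} gives $|E(H)|\le2k\tau p$ at all times.

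Suppose that $f$ rounds have each ended with a request. Let $Z\ge fp/(8\tau)$ be the total size of these requests and $I$ the number of links received. A requested pair that is not missed has a matched terminal, and at most $p$ pairs are missed, so $Z\le2I+p$. By induction, step (a) finds at most $Rp$ paths per round. Hence at most $fhRp/\eta\le Z/4$ edges have been deleted, and $I\le2k\tau p+Z/4$. It follows that $Z\le10k\tau p$ and $f\le80k\tau^2$. A phase has at most $f+1$ rounds and a group has at most $1+\log_2N$ phases, which completes the induction.

Each level multiplies the length of a walk by at most $h$, and the number of uses of a link by at most $\eta$. So the final bounds are $h^r$ and $\eta^r$.

To answer a request, run depth-first search in the layered graph $V(H)\times\{0,\dots,h\}$, discard every node from which the search retreats, and shortcut each walk found to a path. Discarded nodes stay useless, because edges and unmatched sinks only disappear. An answer therefore takes $O(hk\tau p)$ time. The time $t_j$ of a call at level $j$, not counting its host, satisfies
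\[ t_j\le KR\,t_{j-1}+O\big(K^{j+1}R^2hk\tau^3+K^jh^j\big). \]
Since $K^r\le2^rN$, and $K$, $R^r$, $\eta^r$ are all at most $N^{O(1/r)}(r\log N)^{O(r)}$, the lemma follows.
\end{proof}

We now let a capacitated graph play the host.

\begin{lem}\label{lem:short}
Suppose we are given integer capacities $c\ge1$, lengths $z\ge0$, and $N\ge m+n$ pairs of vertices. In time $N^{1+o(1)}\Gamma^{O(1)}$ we can route some of the pairs on walks of $z$-length at most $2L$, and output these pairs, the load $x(e)$ on each edge, and lengths $y\ge0$ such that:
\begin{enumerate}
\item $x(e)\le\rho\,c(e)$ for all $e$, for a fixed integer $\rho=O(\Gamma^3\log n)$;
\item $\sum_ec(e)y(e)\le3N$, and every unrouted pair is at $(z+y)$-distance at least $1$.
\end{enumerate}
\end{lem}

\begin{proof}
Run $\Route$ with a separate terminal for each end of each pair. Let $\bar z$ be $\min\{z,1\}$ rounded down to a multiple of $1/n$. Replace each edge $e$ by parallel copies $i=0,\dots,\lceil\log_2n\rceil+1$, with capacity $\Gamma c(e)$ and cost $\bar z(e)+y_i$. The \emph{surcharges} are $y_0=0$ and $y_i=2^{i-1}/n$.

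To answer a request, send at most one unit from each source and to each sink. Use Theorem~\ref{thm:mcf} to maximize $1-\frac1{2n}$ times the flow value, minus the cost. (Capacities may be truncated at $N+1$.) Make the flow acyclic and return the endpoints of its paths as links.

By optimality each path costs less than $1$, so its $z$-length is at most $2$ and it avoids the last copies. Let $y'(e)$ be the surcharge of the first unsaturated copy of $e$. A missed pair is at $(\bar z+y')$-distance at least $1$, or else the flow could be improved. If $y'(e)=y_i>0$, then $\Gamma c(e)$ paths use copy $i-1$, and $y_i\le2y_{i-1}+1/n$. Each path has fewer than $n$ edges and total surcharge below $1$, so $\Gamma\sum_ec(e)y'(e)\le3N$. Let $y$ be the sum of the functions $y'$ over the at most $\Gamma$ requests.

Finally, each request sends $O(\Gamma c(e)\log n)$ links through $e$, and each link is used at most $\Gamma$ times. The loads are obtained by repeating the path decompositions.
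\end{proof}

\subsection{Finding an Expander or a Spread Metric}

Let $\zeta=1/(64r)$. Call lengths $\ell$ \emph{spread} if every set of $\dist_\ell$-diameter less than $1$ has demand at most $(1-\zeta)\bd(V)$. The next lemma replaces the linear programs of \cite{LR99,BJS26,Ana26}.

\begin{lem}\label{lem:either}
Let $\beta=448rL=r^{O(r)}$. Given a connected graph $G$, demands $\bd$ and a parameter $\psi$, we can compute deterministically in time $T_r$ one of the following:
\begin{enumerate}
\item spread lengths $\ell$ with $w(\ell)\le9\psi\,\bd(V)$; or
\item a set $X$ with $\bd(X)\ge\bd(V)/8$ and $w(X,V\sm X)\le\psi\,\bd(V\sm X)$, such that $\bd|_X$ is $(\psi/\beta)$-linked in $G[X]$.
\end{enumerate}
\end{lem}

\begin{proof}
We try to route the edges of a Hamming graph, and then trim.

\paragraph{Tokens.} Let $b=\lceil(2m)^{1/r}\rceil$ and $t=b^r\ge n$. Place the $t$ \emph{tokens} of $[b]^r$ on the vertices, with at most $\lfloor2t\,\bd(v)/\bd(V)\rfloor$ on $v$; these bounds sum to at least $2t-n\ge t$. Each token thus accounts for demand $\bd(V)/(2t)$. For every token, position $i\in[r]$ and digit in $[b]$, pair the token with the one obtained by writing that digit in position $i$. This gives $N=rbt=m^{1+O(1/r)}2^{O(r)}$ pairs. Put $u=\psi\,\bd(V)/N$ and $c(e)=\lfloor w(e)/u\rfloor$, and set aside the edges with $c(e)=0$.

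\paragraph{Multiplicative weights.} Let $F(e)$ be the total load so far, initially $0$. Perform $M=\rho\lceil\log_22m\rceil$ iterations. Each one applies Lemma~\ref{lem:short} with
\[ z(e)=\frac{N\pi(e)}{c(e)\sum_{e'}\pi(e')},\qquad\text{where}\quad\pi(e)=2^{\lfloor F(e)/(\rho c(e))\rfloor}, \]
and adds $x$ to $F$.

Suppose some iteration leaves at least $N/(16r)$ pairs unrouted. Output $\ell=z+y$, with length $1$ on the edges set aside. Then $w(\ell)\le2u\cdot4N+um\le9\psi\,\bd(V)$. A set of diameter less than $1$ omits an end of every unrouted pair, and a token lies in at most $2rb$ pairs. So the set omits at least $t/(32r)$ tokens, and hence demand at least $\zeta\,\bd(V)$. This is outcome~1.

Suppose no iteration does. In each one $\sum_ex(e)z(e)\le2LN$, that is, $\sum_e\pi(e)x(e)/c(e)\le2L\sum_e\pi(e)$. As $2^a\le1+a$ on $[0,1]$, the potential $\sum_e2^{F(e)/(\rho c(e))}$ grows by a factor of at most $1+4L/\rho$ per iteration. At the end, therefore, $F(e)/M\le7L\,c(e)$. Call a pair \emph{good} if it was routed in at least half of the iterations. At most $N/(8r)$ pairs are not good, and for every pseudometric $D$,
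\begin{equation}\label{eq:good}
\sum_{q\text{ good}}D(s_q,t_q)\le14L\,w(D)/u.
\end{equation}

\paragraph{A linked part of the demand.} The \emph{route} from one token to another rewrites positions $1,\dots,r$ in order. It is \emph{intact} if its $r$ pairs are good. Each pair lies on $t/b$ of the $t^2$ routes, so at most $t^2/8$ routes are not intact. Call a token \emph{good} if at least $3t/4$ of the routes starting at it are intact. At least $t/2$ tokens are good, and dynamic programming over the positions finds them in $O(N)$ time.

Fix $D$, and let $\lambda(a)$ be the total $D$-length of the intact routes starting at token $a$. Two good tokens $a,o$ have intact routes to at least $t/2$ common destinations, so $D(a,o)\le2(\lambda(a)+\lambda(o))/t$. Choosing a good $o$ that minimizes $\lambda$ gives
\[ \sum_{a\text{ good}}D(a,o)\le\frac4t\sum_a\lambda(a)\le\frac4b\sum_{q\text{ good}}D(s_q,t_q). \]
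Let $\bb$ place demand $\bd(V)/(2t)$ at each good token. Then $\bb\le\bd$ and $\bb(V)\ge\bd(V)/4$. By \eqref{eq:good}, $\bb$ is $\alpha$-linked in $G$ for $\alpha=\psi/(28rL)$.

\paragraph{Trimming.} As in \cite{SW19,LP20}, we finish with a minimum cut. Find a set $Z$ minimizing $w(Z,V\sm Z)+\alpha\bb(Z)-\frac\alpha8\bd(Z)$, and let $X=V\sm Z$. Comparison with $\emptyset$ gives $w(X,Z)\le\frac\alpha8\bd(Z)$ and $\bb(Z)\le\bd(V)/8$, so $\bd(X)\ge\bd(V)/8$. Comparison with $Z\cup S$ gives, for all $S\subseteq X$,
\begin{equation}\label{eq:trim}
w(S,Z)+\tfrac\alpha8\bd(S)\le w(S,X\sm S)+\alpha\bb(S).
\end{equation}
Let $D$ be a pseudometric on $X$, and let $W$ be its cost in $G[X]$. Choose $o\in X$ to minimize $\Delta=\sum_{v\in X}\bb(v)D(v,o)$, and put $B=\sum_{v\in X}w(\{v\},Z)D(v,o)$. Extend $D$ to $V$ by placing all of $Z$ at $o$. Linkedness of $\bb$ gives $\alpha\Delta\le W+B$. Integrating \eqref{eq:trim} over the sets $\{v:D(v,o)>\theta\}$, $\theta\ge0$, gives
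\[ B+\tfrac\alpha8\sum_{v\in X}\bd(v)D(v,o)\le W+\alpha\Delta. \]
Adding the two inequalities shows that $\bd|_X$ is $(\alpha/16)$-linked in $G[X]$, which is outcome~2.

The running time is dominated by $M$ calls to Lemma~\ref{lem:short} and one minimum cut.
\end{proof}

\subsection{Rounding Spread Metrics}

Following Seymour \cite{Sey95}, and as in \cite{BJS26,Ana26}, we want to pay for a partition in proportion to how much it shrinks the parts. To do so in near-linear time, we start from singletons and coarsen until the entropy stops halving.

\begin{lem}\label{lem:round}
Given spread lengths $\ell$ on a connected graph, we can compute deterministically, in time $\tilde O(m\log r)$, either one of the following, as desired. In both, every part has demand at most $(1-\zeta/2)\bd(V)$.
\begin{enumerate}
\item[(a)] A partition $\cP$ with $w(\cP)=O(\log n)\,w(\ell)$.
\item[(b)] A partition $\cP$ with $w(\cP)=O\big(r^2\log(r\log n)\big)\,\cH(\cP)\,w(\ell)$.
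\end{enumerate}
\end{lem}

The coarsening step is a form of cone growing \cite{EEST08}.

\begin{lem}\label{lem:cone}
Suppose we are given $\lambda>0$ and centers $o_i$ with weights $q_i>0$, where $\sum_iq_i\le1$. Put $b_i=\lceil\log_2(3/q_i)\rceil/\lambda$ and $g(v)=\min_i(\dist_\ell(v,o_i)+b_i)$. In time $\tilde O(m)$ we can find a partition $\cP=\{P_i\}$, with empty parts allowed, such that $w(\cP)\le3\lambda w(\ell)$ and $\dist_\ell(v,o_i)\le g(v)$ for all $v\in P_i$.
\end{lem}

\begin{proof}
Partition $V$ into sets $V_i$ according to an index attaining $g(v)$. Give the arc $x\to y$ the reduced length $\ell(xy)+g(x)-g(y)$, which lies in $[0,2\ell(xy)]$. Process the indices in any order. For index $i$, work in the remaining graph. Let $S_t$ be the set of vertices within reduced distance $t$ of the remaining part of $V_i$, let $\partial(t)$ be the weight leaving $S_t$, and let
\[ \nu(t)=q_iw(\ell)+\int_0^t\partial(\theta)\,d\theta. \]
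Run Dijkstra's algorithm until the first $t$ with $\partial(t)\le\lambda\nu(t)$, and remove $P_i=S_t$.

An edge $e$ contributes at most $2w(e)\ell(e)$ to the integrals, and only for the first part that touches it. Hence $w(\cP)\le3\lambda w(\ell)$, and $\nu(t)\le3w(\ell)$. Before the stop we have $\nu'>\lambda\nu$, so $\nu(t)\ge q_iw(\ell)e^{\lambda t}$ and $t\le b_i$. Thus each $y\in P_i$ has some $x\in V_i$ with $\dist_\ell(x,y)+g(x)-g(y)\le b_i$. Adding $\dist_\ell(o_i,x)=g(x)-b_i$ gives $\dist_\ell(o_i,y)\le g(y)$.
\end{proof}

\begin{proof}[Proof (Lemma~\ref{lem:round})]
For (a), use all vertices as centers, with $q_i=1/n$ and $\lambda=3\lceil\log_23n\rceil$. Every part has diameter at most $2/3$.

For (b), let $J=\lceil\log_2(2\zeta^{-1}\log_2n)\rceil$. We maintain a partition in which each part has a center. Its \emph{radius} is the demand-weighted average distance from a vertex to the center of its part. Start with singletons, whose radius is $0$. Given a partition of entropy $\cH$, apply Lemma~\ref{lem:cone} to the centers of the parts $P$ with positive demand, using weights $\bd(P)/\bd(V)$ and $\lambda=4J(\cH+3)/\zeta$. The radius grows by at most $(\cH+3)/\lambda=\zeta/(4J)$.

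During the first $J$ steps the radius is therefore at most $\zeta/4$. By Markov's inequality, at most a $\zeta/2$ fraction of the demand is at distance $1/2$ or more from its center. Since $\ell$ is spread, every part has demand at most $(1-\zeta/2)\bd(V)$, and so the entropy is at least $\zeta/2$. The entropy starts at no more than $\log_2n$, so one of these $J$ steps produces a partition with entropy $\cH'\ge\cH/2$. Output it. Its weight is at most $12J(\cH+3)w(\ell)/\zeta=O(J/\zeta^2)\,\cH'w(\ell)$.
\end{proof}

\subsection{Completing the Proof of Theorems~\ref{thm:wbcut} and~\ref{thm:decomp}}

\begin{proof}[Proof (Theorem~\ref{thm:wbcut})]
If the heaviest part of a partition of $Y$ has demand $(1-\theta)\bd(Y)$, then some union $S$ of parts has $\min\{\theta,1/4\}\,\bd(Y)\le\bd(S)\le\bd(Y)/2$. Take all the other parts when $\theta\le1/2$, and otherwise add parts in decreasing order of demand. To \emph{peel} the partition means to remove this $S$ from $Y$.

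Start with $Y=V$, and repeat the following while $\bd(Y)>2\bd(V)/3$. If $G[Y]$ is disconnected, peel its components, at no cost. Otherwise, apply Lemma~\ref{lem:either} to $G[Y]$ with parameter $\beta\psi$. (If $Y$ is a single vertex, take $X=Y$.)
\begin{itemize}
\item In outcome 1, peel the partition of Lemma~\ref{lem:round}(a).
\item In outcome 2, if $\bd(X)\ge2\bd(V)/3$, return $A=X$. Otherwise peel $\{X,Y\sm X\}$.
\end{itemize}
Every removed set $S$ satisfies $w(S,Y\sm S)=O(r\beta\psi\log n)\,\bd(S)$, and so does $Y\sm X$ when we return $X$. In that case $(A,V\sm A)$ satisfies (Prune). If instead the loop ends, then $\bd(V)/3\le\bd(Y)\le2\bd(V)/3$, and $(Y,V\sm Y)$ satisfies (Cut). Each iteration ends the loop, makes $G[Y]$ connected, or removes an $\Omega(1/r)$ fraction of its demand. So there are $O(r)$ iterations.
\end{proof}

\begin{proof}[Proof (Theorem~\ref{thm:decomp})]
We process sets $Y$ recursively, starting with $V$. A single vertex, or a set of zero demand, becomes a part. A disconnected set is split into its components. Otherwise, apply Lemma~\ref{lem:either} to $G[Y]$ with parameter $\beta\psi$. In outcome 1, recurse on the parts of the partition $\cP_Y$ from Lemma~\ref{lem:round}(b). In outcome 2, make $X$ a part and recurse on $Y\sm X$. Every final part is $\psi$-linked in its induced subgraph.

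Outcome 2 cuts weight at most $8\beta\psi\,\bd(X)$, which sums to at most $8\beta\psi\,\bd(V)$. Outcome 1 cuts weight at most $r^{O(r)}\psi\log\log n\cdot\bd(Y)\cH(\cP_Y)$. By the chain rule for entropy, the sum of $\bd(Y)\cH(\cP_Y)$ over all splits equals $\bd(V)$ times the entropy of the final partition, so it is at most $\bd(V)\log_2n$. The total cut weight is thus at most $r^{O(r)}\psi\log n\log\log n\cdot\bd(V)$, which is at most $\epsilon\,\bd(V)/2$ for the stated $\psi$.

Both outcomes shrink the demand by a factor $1-\Omega(1/r)$, so the recursion has depth $O(r\log(nU))$. The sets at one depth are disjoint, and the running time follows.
\end{proof}

\section{The Remaining $\log\log n$ Factor}\label{sec:loglog}

\subsection{Weak Decompositions with Optimal Overhead}

In a weak decomposition, as used for example in \cite{FLL25}, the clusters route their product demands simultaneously in $G$, and the flow may leave its cluster.

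\begin{defn}
A partition $\cP$ is \emph{weakly $\psi$-linked} if every pseudometric $D$ on $V$ satisfies
\[ \psi\sum_{P\in\cP}\min_{o\in V}\sum_{v\in P}\bd(v)D(v,o)\le w(D). \]
\end{defn}

\begin{theorem}\label{thm:weak}
There is a Las Vegas algorithm that, in expected polynomial time, computes a weakly $\psi$-linked partition with $w(\cP)=O(\psi\log n)\,\bd(V)$. This bound is tight.
\end{theorem}

The idea is that $k$ independent samples from a smooth distribution can be rounded together at only $\sqrt k$ times the cost of one, as in \cite{BHH08}. Conditioning on them leaves little information for a further sample, by the pinning argument of \cite{RT12}.

Put $\mu=\bd/\bd(V)$ and $c=w/(\psi\,\bd(V))$. Discard the edges with $c(e)<1/m$, whose total $c$-weight is at most $1$. A \emph{kernel} $p$ assigns to each vertex $v$ a distribution $p_v$ on its component. Draw $v\sim\mu$ and $u\sim p_v$. The kernel is \emph{$\kappa$-routable} if $\E\dist_\ell(v,u)\le\kappa\,c(\ell)$ for all lengths $\ell$. For a partition $\cP$ refining the components, let $P(v)$ be the part containing $v$, and let $q_P$ be the law of $u$ given $v\in P$ (uniform on $P$ if $\mu(P)=0$). Define, in nats,
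\[ I(p\mid\cP)=I(v;u\mid P(v))=\E\,\mathrm{KL}(p_v\,\|\,q_{P(v)}). \]
A kernel is \emph{$\ell$-smooth} if $p_x\le e^{2\ell(xy)}p_y$ whenever $x$ and $y$ are adjacent and lie in the same part.

\begin{lem}\label{lem:smooth}
Given $\eta>0$ and a $\kappa$-routable kernel $p$ with $I(p\mid\cP)\le h$, we can find lengths $\ell$ with $c(\ell)\le h/\eta$ and an $\ell$-smooth, $(\kappa+2\eta)$-routable kernel. The time is polynomial in the input size and $h/\eta^2$.
\end{lem}

\begin{proof}
We use the exponential kernels of rate-distortion theory. Let $p^\ell_v(u)=q_{P(v)}(u)e^{-\dist_\ell(v,u)}/Z_v(\ell)$, where $Z_v(\ell)$ is the normalizing constant. This kernel is $\ell$-smooth. Put
\[ \Phi(\ell)=-\E\ln Z_v(\ell)-(\kappa+\eta)c(\ell). \]
By Jensen's inequality, $-\ln Z_v(\ell)\le\mathrm{KL}(p_v\|q_{P(v)})+\E_{u\sim p_v}\dist_\ell(v,u)$. Hence $\Phi(\ell)\le h-\eta\,c(\ell)$.

Start from $\ell=0$, where $\Phi=0$. If $p^\ell$ is not $(\kappa+2\eta)$-routable, a linear program finds $\ell'$ with $c(\ell')=1$ and $\E_{p^\ell}\dist_{\ell'}>\kappa+2\eta$. Add $\theta\ell'$ to $\ell$, where $\theta=\eta/m^2$. We have $\dist_{\ell+\theta\ell'}\ge\dist_\ell+\theta\dist_{\ell'}$, and finite $\ell'$-distances are at most $m$. For a random variable $Y\in[0,m]$,
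\[ -\ln\E e^{-\theta Y}\ge1-\E e^{-\theta Y}\ge\theta\,\E Y-\theta^2m^2/2. \]
So $\Phi$ increases by at least $\theta\eta-\theta^2m^2/2=\eta^2/(2m^2)$. The process stops after at most $2hm^2/\eta^2$ steps, and $\Phi(\ell)\ge0$ gives $c(\ell)\le h/\eta$.
\end{proof}

\begin{lem}\label{lem:pin}
Given an $\ell$-smooth kernel $p$ and an integer $k\ge1$, we can sample a refinement $\cP'$ of $\cP$, in expected time polynomial in the input size and $k$, such that
\[ \E[c(\cP')-c(\cP)]\le4\sqrt k\,c(\ell)\qquad\text{and}\qquad\E\,I(p\mid\cP')\le\frac{\ln n}k. \]
\end{lem}

\begin{proof}
Let $\Pi_x=p_x^{\otimes k}$ and $\bar\Pi=\frac1n\sum_x\Pi_x$. We use correlated sampling \cite{Hol09}. Draw a stream of independent pairs $(Y,\xi)$ with $Y\sim\bar\Pi$ and $\xi$ uniform in $[0,n]$. Let $Y_x$ be the first $Y$ with $\xi\,\bar\Pi(Y)\le\Pi_x(Y)$. Each pair is accepted by $x$ with probability $1/n$. Moreover $Y_x\sim\Pi_x$, and $\Pr[Y_x\ne Y_y]\le2\,\mathrm{TV}(\Pi_x,\Pi_y)$. Refine $\cP$ according to the value of $Y_x$.

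For an edge $xy$ inside a part, smoothness gives
\[ \mathrm{KL}(p_x\|p_y)\le\sum_u(p_x(u)-p_y(u))\ln\frac{p_x(u)}{p_y(u)}\le4\ell(xy)^2\sum_u\max\{p_x(u),p_y(u)\}\le8\ell(xy)^2. \]
By Pinsker's inequality $\mathrm{TV}(\Pi_x,\Pi_y)\le2\sqrt k\,\ell(xy)$, which proves the first bound.

Let $u_1,u_2,\dots$ be independent samples from $p_v$, and write $\mathsf H$ for Shannon entropy. The quantities
\[ I_j=I(v;u_{j+1}\mid P(v),u_1,\dots,u_j)=\mathsf H(u_{j+1}\mid P(v),u_1,\dots,u_j)-\mathsf H(u\mid v) \]
are nonincreasing in $j$, and their sum is at most $\mathsf H(v)\le\ln n$. So $I_k\le(\ln n)/k$. Now $\E\,I(p\mid\cP')$ is the same expression as $I_k$, with $Y_v$ in place of $(u_1,\dots,u_k)$ and with the stream added to the conditioning. Extra conditioning cannot increase entropy, so $\E\,I(p\mid\cP')\le I_k$.
\end{proof}

\begin{proof}[Proof (Theorem~\ref{thm:weak})]
Start with the partition into components, and let $p_v$ be the point mass at $v$. This kernel is $0$-routable. Phase $i=0,1,\dots$ begins with $I(p\mid\cP)\le h_i=4^{-i}\ln n$. Apply Lemma~\ref{lem:smooth} with $\eta_i=(2/3)^i$. Then apply Lemma~\ref{lem:pin} with $k_i=3\cdot4^{i+1}$, repeating until both quantities are at most three times their bounds. Each trial succeeds with probability at least $1/3$. The information drops to at most $h_{i+1}$, and the phase cuts $c$-weight at most
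\[ 12\sqrt{k_i}\,h_i/\eta_i=O\big((3/4)^i\log n\big). \]
Stop when $h_i\le2^{-9}$. Then $c(\cP)=O(\log n)$, and $p$ is $6$-routable because $\sum_i2\eta_i\le6$.

Call $v$ \emph{good} if $\mathrm{TV}(p_v,q_{P(v)})\le1/4$, and \emph{bad} otherwise. By the inequalities of Pinsker and Markov, the bad vertices have measure at most $1/8$. Fix $D$, and let $e_v=\E_{u\sim p_v}D(v,u)$. For good $v,o$ in one part, $p_v$ and $p_o$ overlap in mass at least $1/2$, so $D(v,o)\le2(e_v+e_o)$. Let $o_P$ be a good vertex of $P$ minimizing $e_o$, or any vertex if there is none. Then
\begin{equation}\label{eq:weak}
\sum_{v\text{ good}}\mu(v)D(v,o_{P(v)})\le4\,\E\,e_v\le24\,c(D).
\end{equation}

In each part $P$, find $Z_P\subseteq P$ minimizing $c(Z_P,P\sm Z_P)+\mu(Z_P\cap\mathrm{good})-\mu(Z_P\cap\mathrm{bad})$. Comparison with $\emptyset$ shows that these cuts have total $c$-weight at most $1/8$, and that $Z=\bigcup_PZ_P$ has measure at most $1/4$. By minimality, every $S\subseteq X_P:=P\sm Z_P$ satisfies $\mu(S\cap\mathrm{bad})\le c(S,X_P\sm S)+\mu(S\cap\mathrm{good})$. Integrating over the level sets of $D(\cdot,o_P)$ and using \eqref{eq:weak}, we get
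\[ \psi\sum_P\sum_{v\in X_P}\bd(v)D(v,o_P)\le49\,w(D). \]
Output the sets $X_P$, and recurse on $G[Z]$ with parameter $2\psi$ until no demand remains. Level $j$ contributes $49\cdot2^{-j}w(D)$ to the right-hand side, and cuts weight $O(2^j\psi\log n\cdot4^{-j}\bd(V))$. The result is weakly $(\psi/98)$-linked, and we rescale $\psi$.

For tightness, take the hypercube $\{0,1\}^k$ with unit weights and all demands equal to $8/\psi$. Taking $D$ to be Hamming distance shows that in a weakly $\psi$-linked partition, the average distance to the center of a part is at most $k/16$. By subadditivity of entropy, $\sum_P|P|\log_2|P|\le nk/2$. The edge-isoperimetric inequality $w(P,V\sm P)\ge|P|(k-\log_2|P|)$ then gives $w(\cP)\ge nk/4=\psi\,\bd(V)\log_2n/32$.
\end{proof}

This proof does not yield induced expanders, since the routing from one phase is reused after edges that it crosses have been cut.

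\subsection{A Lower Bound on the Fine-Grained Flow-Cut Gap}

Anand \cite[Theorem 1.5]{Ana26} shows that a graph that is not a $\phi$-flow expander has a set $S$, of at most half the volume, with at most $O(\phi\log\log n)\vol(S)\log(\vol(V)/\vol(S))$ boundary edges. He conjectures that the factor $\log\log n$ can be removed, which would give overhead $O(\log n)$ by recursion. The conjecture is false.

\begin{theorem}\label{thm:gap}
For infinitely many $n$, there is a graph with real weights and unit demands in which $w(S,V\sm S)\ge|S|\ln(n/|S|)$ whenever $|S|\le n/2$, but the product demand needs congestion $\Omega(\sqrt{\log\log n})$. The same gap holds for simple unweighted graphs with degrees as demands.
\end{theorem}

\begin{proof}
Let $k$ be large, and let $\mu$ be the uniform probability measure on the centered box $B\subset\mathbb R^k$ with side lengths $1/\sqrt i$, $i=1,\dots,k$. Implied constants are absolute.

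\paragraph{Isoperimetry.} The uniform measure on a box with sides at most $a$ is an $a$-Lipschitz image of Gaussian measure. By Gaussian isoperimetry \cite{Bor75}, a subset of relative measure $\theta\le3/4$ therefore has normalized perimeter $\Omega(a^{-1}\theta\sqrt{\ln(1/\theta)})$ inside the box. We claim that
\begin{equation}\label{eq:iso}
\text{every }T\subseteq B\text{ with }\mu(T)=e^{-h}\le3/4\text{ has perimeter }\Omega(h\,\mu(T)).
\end{equation}
For $h<4$, take $a=1$. Otherwise let $j=\lfloor h/4\rfloor$, and cut each side $i\le j$ into $\lceil\sqrt{j/i}\,\rceil$ equal intervals. This gives at most $2^j\sqrt{j^j/j!}\le e^{h/2}$ boxes with sides at most $1/\sqrt j$. In each of them $T$ has relative measure at most $e^{-h/2}$. Summing their bounds proves \eqref{eq:iso}.

\paragraph{Directions.} Kashin's theorem \cite{Kas77} gives an orthogonal matrix $O$ with $\|g\|_1+\|Og\|_1=\Omega(\sqrt k\,\|g\|_2)$ for all $g$. So there is a union $\Sigma$ of two orthogonal bases, with vectors of length $\sqrt k$, such that
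\begin{equation}\label{eq:kashin}
\E_{\sigma\in\Sigma}|\langle\sigma,g\rangle|=\Omega(\|g\|_2)\qquad\text{for all }g.
\end{equation}
Let $\|\cdot\|$ be the norm whose unit ball $C$ is the convex hull of $\pm\Sigma$; it satisfies $\|\cdot\|\le\|\cdot\|_2$. The body $C$ is covered by $\binom{4k}k$ simplices of volume at most $k^{k/2}/k!$. Its volume is thus at most $2^{O(k)}$ times that of the Euclidean unit ball. For a uniform unit vector $e$, this volume ratio equals $\E\|e\|^{-k}\ge(\E\|e\|)^{-k}$, so $\E\|e\|=\Omega(1)$. Averaging over rotations, we can rotate $\Sigma$ so that independent $x,y\sim\mu$ satisfy
\[ \E\|x-y\|=\Omega(\E\|x-y\|_2)=\Omega(\sqrt{\log k}). \]

\paragraph{The graph.} Cut each side of $B$ into $k^{20}$ equal intervals. The $n=k^{20k}$ cells, of diameter at most $k^{-19}$, are the vertices; give them demand $1/n$ for now. Let $\theta=k^{-4}$ and $\gamma=k^{-8}$, and put
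\[ \xi(x)=(1-\theta)x+\gamma\sum_{\sigma\in\Sigma}t_\sigma\sigma, \]
with independent uniform $t_\sigma\in[0,1]$. This point always lies in $B$. Draw $x\sim\mu$ and a uniform $\sigma\in\Sigma$. Join two cells by an edge of the \emph{first kind}, with weight $\ln n$ times the probability that $x$ and $\xi(x)$ lie in those cells. Join them by an edge of the \emph{second kind}, with weight $1/\gamma$ times the probability that $x$ and $x+\gamma\sigma$ do.

Let $D$ be the $\|\cdot\|$-distance between cell centers. Then
\[ w(D)\le\ln n\,(\theta\sqrt k+2k\gamma+2k^{-19})+(\gamma+2k^{-19})/\gamma\le2, \]
while the average distance is $\Omega(\sqrt{\log k})=\Omega(\sqrt{\log\log n})$. This proves the congestion bound.

\paragraph{Cuts.} Let $S$ be a union of cells with $\mu(S)\le1/2$, and put $f(x)=\Pr[\xi(x)\in S]$. If $\int|f-1_S|\,d\mu\ge\mu(S)/8$, the edges of the first kind leaving $S$ weigh at least $\mu(S)\ln n/8$, which suffices. Otherwise every set $\{f>t\}$ with $t\in[1/4,3/4]$ has measure between $\mu(S)/2$ and $3\mu(S)/2$. The co-area formula and \eqref{eq:iso} then give
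\[ \int\|\nabla f\|_2\,d\mu=\Omega\big(\mu(S)\ln(1/\mu(S))\big). \]
Let $z$ be $\xi(x)$ with $t_\sigma$ set to $0$. Differentiating the average over $t_\sigma$ gives
\[ \langle\sigma,\nabla f(x)\rangle=\frac{1-\theta}\gamma\,\E\big[1_S(z+\gamma\sigma)-1_S(z)\big]. \]
In particular $f$ is Lipschitz. For $x\sim\mu$, the law of $z$ has density at most $(1-\theta)^{-k}\le2$ with respect to $\mu$. So the edges of the second kind leaving $S$ weigh at least $\frac12\E_\sigma\int|\langle\sigma,\nabla f\rangle|\,d\mu$. By \eqref{eq:kashin}, this is $\Omega(\mu(S)\ln(1/\mu(S)))$. Scaling the demands by $n$ and the weights by $\Theta(n)$ proves the first statement.

\paragraph{Removing the weights.} Merge parallel edges. Replace each vertex by a clique on $n^5$ vertices, and each edge $e$ by $\lceil n^3w(e)\rceil$ disjoint perfect matchings between two cliques. There are now $n'=n^6$ vertices, each with at most $n^4$ matching edges, so all degrees are $(1+o(1))n^5$. The metric $D$ has cost $O(n^3n')$ and the same average distance.

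Let $\varphi(S)=s\ln(n'/s)$, where $s=\min\{|S|,n'-|S|\}$. A union of cliques has at least $n^3\varphi(S)$ boundary edges. Round any other set to the nearest union of cliques, and suppose that $j$ vertices move. The boundary shrinks by at least $j(n^5/2-n^4)$, while $n^3\varphi$ changes by at most $jn^3\ln n'$. So the bound $n^3\varphi(S)$ holds for every set, and the gap is preserved.
\end{proof}

Consequently, the factor $\log\log n$ in Lemma~\ref{lem:round}(b) cannot be reduced below its square root. Theorem~\ref{thm:gap} is not a lower bound on the overhead itself. Whether induced expanders with overhead $O(\log n)$ can be found in polynomial time remains open.

\end{document}
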